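# Values and Poles of Painlevé-I Transcendents. A Hermite–Lindemann Theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a solution of the first Painlevé equation has algebraic Cauchy or Laurent data at no more than one algebraic point. It follows that a cubic anharmonic oscillator with algebraic coefficients is determined by its Stokes multipliers, and that at every pole of the intégrale tritronquée, with at most one exception, the associated oscillator has a transcendental coefficient.

## 1 Introduction

This paper is about the arithmetic nature of the values and poles of the solutions of the first Painlevé equation (P-I)
$$y''=6y^2-z .$$
Every solution is meromorphic in $\mathbb C$. Near a pole $a$ it has an expansion
$$y=\frac1{(z-a)^2}+\frac{a(z-a)^2}{10}+\frac{(z-a)^3}{6}+b(z-a)^4+\cdots ,$$
and it is determined by the pair $(a,b)$.

Masoero [Ma] showed that the pairs $(a,b)$ belonging to a solution $y$ are exactly those for which the cubic oscillator
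$$\psi''(\lambda)=(4\lambda^3-2a\lambda-28b)\,\psi(\lambda)\tag{1}$$
has the Stokes multipliers of $y$. For the intégrale tritronquée this is a pair of quantization conditions, which he solved in the WKB approximation. We ask whether the exact solutions of such conditions can be algebraic numbers.

**Definition.** An algebraic number $z$ is an *algebraic point* of $y$ if either $y(z)$ and $y'(z)$ are algebraic, or $z$ is a pole whose coefficient $b$ is algebraic.

One algebraic point can be prescribed at will. Our result is that there is never a second one.

**Main Theorem.** *A solution of P-I has at most one algebraic point.*

**Corollary.**

1. *If $z_0,y(z_0),y'(z_0)$ are algebraic, then at every other algebraic regular point $z$ at least one of $y(z),y'(z)$ is transcendental. At every pole at least one of $a,b$ is transcendental.*
2. *Two different oscillators (1) with algebraic coefficients have different Stokes multipliers.*
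3. *The intégrale tritronquée has at most one pole with $a$ and $b$ both algebraic, and such a pole would be real.*

Part 1 restates the theorem, and part 2 follows from Masoero's correspondence. Part 3 holds because the tritronquée is real on the real axis, so its non-real poles come in conjugate pairs.

For $y'=y$ the corresponding statement is the Hermite–Lindemann theorem. For the elliptic solutions of $y''=6y^2-c$, with $c$ algebraic, it is Schneider's theorem on $\wp$ [Sc]. In both cases an addition law turns two algebraic points into infinitely many, and P-I has no such law. The Schneider–Lang criterion [La] bounds the number of regular algebraic points over a number field $K$, but the bound grows with $[K:\mathbb Q]$. The Siegel–Shidlovskii method requires linear equations. See [Ga] for an application of it to isomonodromic connections.

Functional transcendence of P-I is due to Nishioka [Ni1, Ni2]. Arithmetic questions on the Riemann–Hilbert correspondence and on isomonodromy are studied in [Si, LL]. We know of no earlier published theorem of Hermite–Lindemann type for P-I.

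The proof has two halves. First, assuming that there are two algebraic points, we construct many auxiliary functions that vanish at this pair of points. They come from a bilinear identity that is the same for all solutions. For this reason, after a rescaling, their heights are $O(N)$ instead of the usual $O(N\log N)$. Second, we prove that functions of such small height cannot all vanish there. This requires a sharp bound for the height of Okamoto's space in a Grassmannian, which we derive from a product formula for the oscillator (1).

Several ideas are borrowed. The Grassmannian description of P-I comes from [SW, KS]. The zero estimate follows the pattern of Philippon's lemma [Ph1] and Faltings' product theorem [Fa]. The $p$-adic scale is that of Dwork's exponential. The product formula is a multiplication kernel in the sense of [KO]; the quartic case is in [HL].

Section 2 describes the formal solutions of the Lax pair near the poles. Section 3 introduces the rescaling and the heights. Section 4 contains the zero estimate and Section 5 the proof of the Main Theorem. Appendices A and B prove the height bound.

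## 2 Poles and Formal Solutions

We use two known facts.

**(F1)** Every solution has order at most $5/2$ [GLS]. The estimates for logarithmic derivatives [Gu], together with $6y=y''/y+z/y$, then give $|y|+|y'|\le|z|^C$ for all large $|z|$ outside a set of radii of finite measure.

**(F2)** P-I has no algebraic solution. Over any differential field containing $\mathbb C(z)$, a solution generates an extension of transcendence degree $0$ or $2$ [Ni1].

### 2.1 The Space of Initial Conditions

Okamoto's space [Ok, DJ] is a smooth algebraic threefold $X=\mathbb C^3\cup\Theta$. Here $\mathbb C^3$ has coordinates $(z,y,y')$, and the divisor $\Theta$ parametrizes the poles. Painlevé's substitution
$$y=v^{-2},\qquad y'=-2v^{-3}+\tfrac12zv+\tfrac12v^2+uv^3\tag{2}$$
gives local coordinates $(z,u,v)$ along $\Theta=\{v=0\}$. On $\Theta$ we have $z=a$ and $u=7b$. P-I is a regular vector field on $X$, transversal to $\Theta$.

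We write $X_z$ for the fibre over $z$, and $x(z)\in X_z$ for the point given by a solution. The Hamiltonian is
$$H=\tfrac12y'^2-2y^3+zy=-v^{-1}-2u+\tfrac18(zv+v^2+2uv^3)^2 .$$
Give $y,y'$ the weights $2,3$, and put $H_0=\frac12y'^2-2y^3$.

**Lemma 1.** *Fix $z$.*

*(i) The polynomials in $y,y'$ of weight at most $\omega$ with a pole of order at most $k$ along $\Theta$ form a space of dimension at most $(k+1)(\omega+1)$.*

*(ii) A polynomial in $y,y'$ without a pole along $\Theta$ is constant.*

*Proof.* Give $u,v$ the weights $6,-1$. The top weight part of a polynomial transforms by $y=v^{-2}$, $y'=v^{-3}(uv^6-2)$. Under this substitution the basis element $y^iy'^{\epsilon}H_0^j$, $\epsilon\in\{0,1\}$, has a pole of order exactly $2i+3\epsilon$. For a given weight these orders are distinct. This proves (i).

If a nonconstant $P$ has no pole, its top part is therefore $cH_0^j$ with $j\ge1$. The polar part of $H^j$ has top term $-j(-2u)^{j-1}/v$, of weight $6j-5$. A top part of $P-cH^j$ of weight between $6j-4$ and $6j-1$ would have no pole, which is impossible. So $P-cH^j$ has a top part of weight $6j-5$ with a simple pole. But $2i+3\epsilon\neq1$. ∎

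**Lemma 2.** *Let $y_i''=6y_i^2-c_i\zeta$ with $c_i\ne0$, for $i=1,2$. If $y_1,y_1',y_2,y_2'$ are algebraically dependent over $\mathbb C(\zeta)$, then $c_1=c_2$ and $y_1=y_2$.*

The case $c_1=c_2$ is in [Ni2].

*Proof.* By (F2), $y_2$ is algebraic over $F=\mathbb C(\zeta,y_1,y_1')$. Also by (F2), sending $y_1$ to the formal solution $\hat y_1\sim(c_1\zeta/6)^{1/2}$ embeds $F$ into the field of Puiseux series at infinity. Extend the embedding to $F(y_2)$. The image $\hat y_2$ is a formal solution, so $\hat y_2^2\sim c_2\zeta/6$.

The differentials of $F(y_2)$ over $\mathbb C(\zeta)$ form a differential module of rank two. Each $dy_i$ is a cyclic vector satisfying $\eta''=12y_i\eta$. Hence the two equations $\eta''=12\hat y_i\eta$ have the same exponential parts, and $\hat y_1\sim\hat y_2$. So $c_1=c_2$. The difference $\delta=\hat y_1-\hat y_2$ satisfies $\delta''=6(\hat y_1+\hat y_2)\delta$, which has no nonzero Puiseux solution. ∎

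### 2.2 The Map to the Grassmannian

Let $\lambda=\mu^2$ and $\mathbb V=\mathbb C((\mu^{-1}))$. We write $f=\sum f_j\mu^{-j}$, and denote by $\mathbb V_N$ the series of degree less than $N$. The *window* $(N,M)$ is the quotient of $\mathbb V_N$ with coordinates $f_j$, $-N<j\le M$.

Put $q=z\mu-\frac45\mu^5$. Conjugating $\partial_z$ and $\partial_\lambda$ by $\mu^{-1/2}e^{q}$ gives
$$\nabla=\partial_z+\mu,\qquad S=S_z=\frac1{2\mu}\partial_\mu-2\mu^3+\frac z{2\mu}-\frac1{4\mu^2}.$$
The Lax pair of P-I [Ka, Ma] takes the form
$$\nabla^2\Psi=(\lambda+2y)\Psi,\qquad S\Psi=-2(\lambda-y)\nabla\Psi-y'\Psi .\tag{3}$$
Let $r=\mu+\sum_{n\ge1} r_n\mu^{-n}$ solve $r'+r^2=\lambda+2y$. The formal solution of (3) is
$$\Psi=\sum_{n\ge0}\psi_n\mu^{-n}=\exp\sum_{n\ge1}\frac{g_n}{n\mu^n},\qquad g_n=4(r_{n+4}-yr_{n+2}).$$
Here $g_n\in\mathbb Z[\frac12][z,y,y']$ has weight at most $n+5$, even if $z$ is given weight $4$. The first terms are $g_1=H$, $g_2=-y$ and $g_3=\frac12y'-\frac18z^2$.

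Put $\tilde\Psi=\nabla\Psi$, and define
$$W=\mathbb C[\lambda]\Psi+\mathbb C[\lambda]\tilde\Psi,\qquad W_N=W\cap\mathbb V_N .$$
We also need the operator $\mathcal L_a=S_a^2-4\lambda^3+2a\lambda$. It acts by
$$\mathcal L_a\mu^i=-2(i+1)\mu^{i+1}+\tfrac{a^2}4\mu^{i-2}+\tfrac a2(i-1)\mu^{i-3}+\tfrac{(2i-1)(2i-5)}{16}\mu^{i-4}.\tag{4}$$

**Lemma 3.**

*(i) $W$ has a basis $w_i=(-\mu)^{i-1}+\sum_{j\ge1}A_{ij}\mu^{-j}$, $i\ge1$, with $A_{ij}\in\mathbb Q[z,y,y']$ having at most simple poles along $\Theta$.*

*(ii) $W_N$ extends to a vector bundle on $X$. A frame along $\Theta$ is*
$$\tilde w_1=w_1/H,\qquad \tilde w_i=w_i-\psi_iw_1/H\quad(2\le i\le N).$$
*In particular, the Plücker coordinates of $w_1,\dots,w_N$ have at most simple poles.*

*(iii) At every point of $X$, the space $W$ is stable under $\lambda$ and $S$, and*
$$\operatorname{res}_\mu f(-\mu)g(\mu)=0\qquad(f,g\in W).$$
*Moreover, $\nabla$ maps sections of $W_N$ to sections of $W_{N+1}$.*

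*(iv) At $(a,b)\in\Theta$ we have $W=\mathbb C[\lambda]\varphi+\mathbb C[\lambda]S\varphi$. Here $\varphi=\sum_{n\ge0}\varphi_n(a,b)\mu^{-n-1}$, with $\varphi_0=1$, solves the formal version $\mathcal L_a\varphi=-28b\varphi$ of (1).*

*Proof.* The system (3) in $\lambda$ is traceless, so
$$\tilde\Psi(\mu)\Psi(-\mu)-\Psi(\mu)\tilde\Psi(-\mu)=2\mu .$$
Hence the odd part of $f(-\mu)g(\mu)$ is a polynomial for $f,g\in W$. Together with (3), this gives (iii) off $\Theta$. It also shows that we can write
$$\frac{\tilde\Psi(\mu)\Psi(\nu)-\Psi(\mu)\tilde\Psi(\nu)}{\mu^2-\nu^2}=\frac1{\mu+\nu}+\sum_{i,j\ge1}A_{ij}\mu^{-i}\nu^{-j}.$$
The matrix $A$ is symmetric, and the coefficient of $\nu^{-i}$ is $w_i$. Applying $\partial_z+\mu+\nu$ gives
$$A_{1j}=\psi_j,\qquad A_{ij}'+A_{i+1,j}+A_{i,j+1}=\psi_i\psi_j.\tag{5}$$

The recursion $2\psi_{n+1}'=2y\psi_n-\psi_n''$ shows inductively that each $\psi_n$ has at most a simple pole. So the $A_{ij}$ have poles of order at most $3$. Equation (5), applied to an entry of maximal pole order, shows that this order is at most $1$. It then gives $\operatorname{res}A_{ij}=-\operatorname{res}\psi_i\operatorname{res}\psi_j$.

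Since $\psi_1=H$ has residue $-1$, the $\tilde w_i$ are regular on $\Theta$. Their degrees there are $-1,1,2,\dots$. This proves (i) and (ii), and (iii) follows by continuity.

On $\Theta$ put $\varphi=\tilde w_1$. The series $\lambda^l\varphi$ and $\lambda^lS\varphi$ have all the degrees just listed, so they span $W$. By (4), $\mathcal L_a\varphi\in W$ has degree at most $-1$, and so it equals $2\varphi_1\varphi$. Finally $\varphi_1=(\psi_2/H)|_\Theta=-14b$. ∎

The recursion for $r_n$ gives the following crude bound.

**(F3)** For $i,j\le k$, the polynomials $A_{ij}$ have degree at most $Ck$. Their coefficients are at most $(2k)^{Ck}$ in absolute value, with denominators dividing $(Ck)!$. The same holds after the substitution (2). The constant $C$ is absolute.

**Lemma 4.** *Fix $z$, and map $X_z$ by $W_N$ to the Grassmannian of the window $(N,M)$, where $M\ge2N$.*

*(i) The image of every curve in $X_z$, and that of $X_z$ itself, has Plücker degree at least $N^2$.*

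*(ii) If $N+M=lN$, the window is the direct sum of the spaces $W_N$ at $l$ suitable points of $X_z$.*

*Proof.* The top weight part of $\psi_n$ is $H_0^n/n!$. So the top parts of the Plücker coordinates are those of the span of $\mu^ie^{H_0/\mu}$, $0\le i<N$. By the hook formula, the coordinate indexed by a partition $\pi$ has as top part a nonzero multiple of $H_0^{|\pi|}$. Hence the coordinates span a space of dimension at least $NM+1$.

The elements of this space have at most a simple pole. By Lemma 1(ii), those vanishing on an irreducible curve other than $\Theta$ are constant multiples of its equation. Those vanishing on $\Theta$, as sections, are the constants. So the image of a curve spans a projective space of dimension at least $NM-1$, and the image of $X_z$ spans one of dimension at least $NM$. In both cases the degree is at least $NM-1\ge N^2$.

For (ii), take points with $y=0$ and $H=\beta_s/\varepsilon$, where $\beta_1,\dots,\beta_l$ are distinct. Replace $\mu$ by $\mu/\varepsilon$ and let $\varepsilon\to0$. The spaces tend to the spans of $\mu^ie^{\beta_s/\mu}$. These are independent in the window, because a nonzero solution of a linear equation of order $lN$ with constant coefficients cannot vanish to order $lN$. ∎

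## 3 Rescaling and Heights

Let $m\in\{1,2\}$, and let $z_1,\dots,z_m$ lie in a number field $K\subset\mathbb C$. Fix an even integer $L\ge4$. Let $N$ be a large multiple of $30$, and put
$$M=LN,\qquad n=N^m,\qquad r=2m+1 .$$
Implied constants may depend on all the fixed data, including $L$, but not on $N$.

### 3.1 The Auxiliary Variety

Consider the smooth variety of dimension $r$
$$\mathcal X=\{(\zeta,x_1,\dots,x_m):\ x_i\in X_{z_i\zeta}\}$$
and the bundles $\mathcal W_k=\bigotimes_iW_k(x_i)$. P-I defines a vector field $D$ on $\mathcal X$ with $D\zeta=1$. A subvariety is *invariant* if $D$ is tangent to it. The operator $\nabla=D+\sum z_i\mu_i$, where $\mu_i$ acts on the $i$-th factor, maps sections of $\mathcal W_k$ to sections of $\mathcal W_{k+1}$.

Let $E$ be the space of functionals on $\mathbb V^{\otimes m}$ of the form
$$\langle R,f\rangle=\sum R_{e,j}\,\zeta^ef_{j_1\dots j_m},\qquad 0\le e<M,\quad -2N<j_i\le M .$$
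Put $\nabla^*R=\partial_\zeta R-R\circ\sum z_i\mu_i$. Then
$$D\langle R,w\rangle=\langle\nabla^*R,w\rangle+\langle R,\nabla w\rangle.\tag{6}$$

### 3.2 Small Numbers

Let
$$\varpi=(N!)^{1/5N},\qquad \Omega=\varpi^5,\qquad K'=K(\varpi).$$
**All heights of vectors, subspaces and varieties are computed in the rescaled coordinates**
$$\hat\mu=\mu/\varpi,\qquad \hat f_j=\varpi^{-j}f_j,\qquad \hat\zeta=\varpi^{-4}\zeta .$$

Let $\mathfrak p$ run over the places of $K'$, with the usual weights $d_{\mathfrak p}=[K'_{\mathfrak p}:\mathbb Q_{\mathfrak p}]/[K':\mathbb Q]$. Call a prime *bad* if it is at most $7$, or if some $z_i$ is not integral above it. Define

- $c_{\mathfrak p}=1$ at the infinite places and above the bad primes;
- $c_{\mathfrak p}=(\log N)/N$ above the other primes $p\le C_0N$, where $C_0$ is a sufficiently large constant;
- $c_{\mathfrak p}=0$ elsewhere.

By Chebyshev's estimate, $\sum d_{\mathfrak p}c_{\mathfrak p}=O(1)$.

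**Definition.** A family of numbers $\alpha\in K'$ is *small* if $|\alpha|_{\mathfrak p}\le e^{O(c_{\mathfrak p}N)}$, uniformly in $\alpha$ and $\mathfrak p$. A family of functionals is small if their rescaled coefficients are.

Smallness is preserved by products of boundedly many factors and by sums of $e^{O(N)}$ terms. The formulas of Stirling and Legendre give the reason for our choice of $\varpi$:
$$\text{the numbers }(\Omega^j/j!)^{\pm1},\quad j=O(N),\quad\text{are small.}\tag{7}$$
In particular, if $R\in E$ is small, so are $\varpi^{4s}\nabla^{*s}R/s!$ for $s\le N$.

### 3.3 Heights of Subspaces and Varieties

We use absolute logarithmic heights, with Euclidean norms at infinity, and the following standard results.

**(H1)** The height of a subspace equals that of its annihilator. It is at most the sum of the heights of spanning vectors, and it is additive on direct sums of ambient spaces. It does not increase under intersection with, or projection to, a coordinate subspace [BG, §2.8].

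**(H2)** Let $\delta$ be the root discriminant of $K'$. A subspace $U$ defined over $K'$ has a basis whose sup-norm heights have sum at most $h(U)+\frac12\dim U\log\delta$ [BV].

**(H3)** The projective height of effective cycles is additive and nonnegative. For a proper intersection with a linear form $f$,
$$h(Z\cdot\operatorname{div}f)\le h(Z)+h(f)\deg Z$$
[BGS, Ph2]. Cutting by coordinate hyperplanes shows that $h(Z)\ge\deg Z\cdot\inf_{x\in Z(\overline{\mathbb Q})}h(x)$.

**(H4)** Let $Z\subset\mathbb P^l$ be a variety of dimension $r$, and let $I_\kappa$ be the space of forms of degree $\kappa$ vanishing on it. Then
$$\lim_{\kappa\to\infty}(r+1)!\,\kappa^{-r-1}h(I_\kappa)=h(Z)+O_r\big(\deg Z\log(l+1)\big).$$
Indeed, the limit is the normalized height [Ha], which is compared with $h(Z)$ in [DP, Prop. 2.1].

**Lemma 5.** *Let $\mathcal K\subset E$ be a subspace defined over $K$, of codimension at most $\frac1{48}\dim E$ and of height $O(N\dim E)$. Then $\mathcal K$ contains a small family whose span has dimension greater than $\frac{23}{24}\dim E$.*

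*Proof.* The extension $K'/K$ has degree at most $5N$ and is unramified above primes $p>N$. The standard bound for the different gives
$$\log\delta\le O(1)+\sum_{p\le N}\log(5Np)=O(N).$$
Take a basis as in (H2), and discard the $\lfloor\frac1{50}\dim E\rfloor$ vectors of largest height. The others have height $O(N)$. By Minkowski's theorem, each can be multiplied by a scalar so that its coordinates are algebraic integers with all conjugates at most $e^{O(N)}$. ∎

For $N\le k\le2N$, let $\iota_k$ map $\mathcal X$ to projective space by the coordinates
$$\hat\zeta^e\hat p_I,\qquad 0\le e\le e_0:=(2N)^mM .$$
Here $\hat p_I$ are the rescaled Plücker coordinates of $\mathcal W_k$ in the $m$-th tensor power of the window $(k,2M)$. There are $e^{O(n)}$ coordinates.

The map $\iota_k$ is birational onto its image, because $\psi_1,\psi_2,\psi_3$ and $z$ determine $y,y'$. It is quasi-finite by Lemma 4(i). By Zariski's main theorem, $\mathcal X$ is open in the normalization $\overline{\mathcal X}$ of the closure of its image. Degrees and heights of subvarieties are those of their closures, pushed forward to projective space.

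On a fibre of $\zeta$, the hyperplane class is $k^{m-1}$ times the sum of the Plücker classes of the factors. Apply Lemma 4(i) to the projection of a subvariety $Y$ to the first factor, and to a general fibre of this projection. We get
$$\deg Y\ge n^{\dim Y}\ \text{ if }\zeta|_Y\text{ is constant},\qquad \deg Y\ge e_0\,n^{\dim Y-1}\ \text{ otherwise}.\tag{8}$$

**Theorem 1.** $\deg\mathcal X=O(n^rN)$ *and* $h(\mathcal X)=O(n^{r+1}N^2)$.

*Proof.* Let $\Gamma_\kappa$ be the space of forms of degree $\kappa$ restricted to $\mathcal X$. In the frames $w_i$, its elements are polynomials of degree $O(\kappa nN)$. By Lemma 3(ii), they have poles of order at most $\kappa k^{m-1}=O(\kappa n/N)$ along each copy of $\Theta$. Lemma 1(i) gives
$$\dim\Gamma_\kappa=O\big(\kappa nN\cdot(\kappa^2n^2)^m\big)=O(\kappa^rn^rN).\tag{9}$$
This bounds the degree. The height is bounded in Appendix B. ∎

The crude bound (F3) would give the height with an extra factor $\log N$. The whole proof depends on removing this factor.

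## 4 The Zero Estimate

**Theorem 2.** *Let $\mathcal R\subset E$ be a small family whose span has dimension greater than $\frac{23}{24}\dim E$. Let $\mathbf x\in\mathcal X$ be a point with $\zeta=1$. Suppose that*
$$\langle\nabla^{*s}R,\mathcal W_N(\mathbf x)\rangle=0\qquad(R\in\mathcal R,\ 0\le s\le N).\tag{10}$$
*If $N$ is large, then $\mathbf x$ lies on an invariant irreducible subvariety $Y$ of some codimension $c\ge1$. Moreover, for one of the maps $\iota_k$,*
$$n^c\deg Y=O(n^rN),\qquad n^ch(Y)=O(n^{r+1}N^2).$$

*Proof.* **Step 1: a chain of degeneracy loci.** Put $s_0=N/5$. For $t=0,\dots,5$ let
$$k_t=2N-ts_0,\qquad \mathcal R_t=\{\varpi^{4s}\nabla^{*s}R/s!:\ R\in\mathcal R,\ s\le ts_0\}.$$
Let $\mathcal N_t(x)$ be the annihilator of $\mathcal R_t$ in $\mathcal W_{k_t}(x)$, and put
$$Z_t=\{x:\ \dim\mathcal N_t(x)\ge(t+1)n/6\}.$$
These sets are closed and defined over $\overline{\mathbb Q}$, and $Z_0\supset\dots\supset Z_5\ni\mathbf x$.

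We claim that $Z_0\ne\mathcal X$. For general $\zeta$, the family $\mathcal R$ has rank greater than $\frac{23}{24}(2N+M)^m$. By Lemma 4(ii), the $m$-th tensor power of the window $(2N,M)$ is a direct sum of fibres of $\mathcal W_{2N}$. On one of them the annihilator has dimension less than $(2N)^m/24\le n/6$, which proves the claim.

The six local dimensions $\dim_{\mathbf x}Z_t$ therefore lie between $0$ and $4$. Two consecutive ones are equal. So some $Z_t$ and $Z_{t+1}$ have a common irreducible component $Y\ni\mathbf x$. Let $c$ be its codimension and put $k=k_t$.

Evaluate a frame of $\mathcal W_k$ on $(t+1)n/6-1$ rescaled coordinate functionals and on enough members of $\mathcal R_t$ to form a square matrix. The determinants $\Delta$ of all such matrices have common zero set $Z_t$. They are linear forms in the coordinates of $\iota_k$, with coefficients bounded by $e^{O(c_{\mathfrak p}nN)}$ at each place.

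**Step 2: multiplicity along $Y$.** Near a general point of $Y$, the spaces $\mathcal N_{t+1}$ form a vector bundle on $Y$. Choose $(t+2)n/6$ independent local sections, and extend them to holomorphic sections $w$ of $\mathcal W_{k_{t+1}}$.

If $Y$ is invariant, let $\mathfrak q$ be its ideal, and put $\sigma=1$ and $w^\sharp=w$.

Otherwise, choose local coordinates with $D=\partial_\eta$ and $Y=\{\eta=\xi_1=\dots=\xi_{c-1}=0\}$. Put
$$\sigma=s_0,\qquad \mathfrak q=(\eta^{\sigma},\xi_1,\dots,\xi_{c-1}),\qquad w^\sharp=\sum_{j=0}^{\sigma}\frac{(-\eta)^j}{j!}\nabla^jw .$$
Then $w^\sharp$ is a section of $\mathcal W_k$, and $\nabla w^\sharp=O(\eta^\sigma)$. By (6), on $Y$ we have $D^j\langle R,w^\sharp\rangle=\langle\nabla^{*j}R,w\rangle=0$ for $j<\sigma$ and $R\in\mathcal R_t$.

In both cases $\langle\mathcal R_t,w^\sharp\rangle\subset\mathfrak q$. Complete the $w^\sharp$ to a frame of $\mathcal W_k$. Each term in the expansion of $\Delta$ then contains at least $n/6$ factors from $\mathfrak q$. Hence $\Delta\in\mathfrak q^{n/6}$.

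**Step 3: Bézout.** Intersect $\overline{\mathcal X}$ successively with $c$ linear combinations of the forms $\Delta$. After each intersection, keep only the components containing $Y$.

Before the last intersection no retained component lies in the common zero set, since $Y$ is a component of that set. There are at most $\deg\mathcal X$ components. So each intersection can be made proper with at most $\deg\mathcal X$ forms $\Delta$ and integer coefficients at most $\deg\mathcal X$. Such a combination has height $O(nN)$.

By Step 2, the final cycle contains $Y$ with multiplicity at least $\sigma(n/6)^c$. Now (H3) and Theorem 1 give
$$\sigma n^c\deg Y=O(n^rN),\qquad \sigma n^ch(Y)=O(n^{r+1}N^2).\tag{11}$$

**Step 4: $Y$ is invariant.** Suppose not, so that $\sigma=N/5$. Note that $e_0\ge nN$.

If $\zeta$ is not constant on $Y$, then (8) gives $\sigma n^c\deg Y\ge n^rN^2/5$. This contradicts (11).

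If $\zeta$ is constant on $Y$, then $\hat\zeta=\varpi^{-4}$ there. Every algebraic point of the closure of $Y$ has height at least
$$e_0\,h(\varpi^{-4})=e_0\cdot\frac{4\log N!}{5N}\gg nN\log N .$$
By (H3) and (8), $\sigma n^ch(Y)\gg n^{r+1}N^2\log N$. This again contradicts (11).

So $Y$ is invariant, and (11) gives the stated bounds. ∎

## 5 Algebraic Points of Painlevé-I Transcendents

Let $z_1,\dots,z_m$ be algebraic points of a solution $y$, and let $K$ contain the coordinates of the points $x(z_i)$. The curve
$$\gamma(\zeta)=\big(\zeta,x(z_1\zeta),\dots,x(z_m\zeta)\big)$$
is a trajectory of $D$. Put $\mathbf x=\gamma(1)$. We say that $R\in E$ *has order $J$* if $\langle R,w\rangle=O(\zeta^J)$ for every holomorphic section $w$ of $\mathcal W_{2N}$ along $\gamma$ near $\zeta=0$.

### 5.1 From the Origin to the Algebraic Point

**Lemma 6.** *There is an integer $\Lambda\ge3$, independent of $L$, with the following property. Let $\mathcal K\subset E$ be defined over $K$ and consist of functionals of order $J=\Lambda M$. Then, for large $N$, every small family in $\mathcal K$ satisfies (10).*

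*Proof.* In this proof $C$ denotes constants independent of $L$ and $\Lambda$, and $N$ is large in terms of both.

If $z_i$ is a regular point, $W_N(x(z_i))$ is spanned by the values of the $w_j$. If it is a pole, the space is spanned by the residues of $w_1$ and of the $Hw_j-\psi_jw_1$. All these sections have polynomial coefficients and at most simple poles. Let $w(\zeta)$ be a tensor product of such sections along $\gamma$. In a factor with $z_i=0$, use the value or the residue itself, as a constant section.

Let $R'=\varpi^{4s}\nabla^{*s}R/s!$, with $R$ in the family and $s\le N$. The function $F(\zeta)=\langle R',w(\zeta)\rangle$ is meromorphic, with poles of order at most two. By (6), it vanishes at $0$ to order at least $J-N-2$. Let $l$ be the number of nonzero poles among the $z_i$. We must show that
$$\alpha=\lim_{\zeta\to1}(\zeta-1)^lF(\zeta)\in K'$$
is zero. By (F3),
$$\sum d_{\mathfrak p}\log^+|\alpha|_{\mathfrak p}\le CM\log N.\tag{12}$$

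By (F1) and (F3), there is a radius $\varrho\in[N^{1/3},2N^{1/3}]$ such that $|F|\le N^{CM}$ on $|\zeta|=\varrho$, with at most $N$ poles inside. Multiply $F$ by $(\zeta-1)^l\prod(1-\zeta/\zeta_\nu)^2$, where $\zeta_\nu$ runs over the poles inside the circle other than $0$ and $1$. The product over $\zeta_\nu$ is at least $e^{-CN}$ in modulus at $\zeta=1$, and at most $N^{CN}$ on the circle. The Schwarz lemma gives
$$|\alpha|\le N^{CM-J/3}.$$

Since $\mathcal K$ is defined over $K$, the same bound holds for every conjugate of $\alpha$ over $K$. These account for a proportion $1/[K:\mathbb Q]$ of the embeddings of $K'$. If $\Lambda>3C([K:\mathbb Q]+1)$, then (12) and the product formula force $\alpha=0$. ∎

From now on $J=\Lambda M$, and we fix an even $L\ge384\Lambda^2$.

### 5.2 Auxiliary Functions Common to All Solutions

**Lemma 7.** *Let $m=2$. There is a subspace $\mathcal K\subset E$ of functionals of order $J$ that satisfies the hypotheses of Lemma 5.*

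*Proof.* For an operator $T$ in the algebra generated by $\lambda$ and $S_0$, put
$$B_T(f\otimes g)=\operatorname{res}_\mu f(-\mu)(Tg)(\mu).$$
By Lemma 3(iii), $B_T$ vanishes on $W(x)\otimes W(x)$ for every $x\in X_0$. Consider, on $\mathbb V_{2N}^{\otimes2}$ and modulo $\zeta^J$, the functionals
$$\zeta^jB_T\big(e^{z_1\zeta\mu}f\otimes e^{z_2\zeta\mu}g\big),\qquad T=\lambda^\alpha S_0^\beta,\quad j<J,\quad \alpha,\beta\le6J.\tag{13}$$
Let $\mathcal K$ be the intersection of $E$ with their span. It is defined over $K$.

*Order.* For a holomorphic section $w(z)$ of $W_{2N}$ along the solution,
$$e^{z\mu}w(z)=\sum_j\frac{z^j}{j!}(\nabla^jw)(0)\in W(x(0))[[z]].\tag{14}$$
So the elements of $\mathcal K$ have order $J$.

*Codimension.* Call $j_1+j_2$ the level of the coordinate $f_{j_1}g_{j_2}$. On $\mathbb V_{2N}^{\otimes2}$ there are $l+4N$ coordinates of level $l+1$. For $l\ge1$, consider the $l$ operators
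$$T=\lambda^\alpha S_0^\epsilon\mathcal L_0^j,\qquad 2\alpha+3\epsilon+j=l,\quad \epsilon\in\{0,1\}.$$
By (4), $T\mu^i=P_T(i)\mu^{i+l}+\text{lower terms}$, where $P_T$ is a polynomial of degree exactly $j$. These degrees are distinct and at most $l$. So the $B_T$ have level $l+1$, and their top parts are independent. Consequently, a functional of level at most $\ell$ lies in the span of these $B_T$ as soon as it satisfies at most $4N(\ell+4N)$ linear conditions.

Now express $R\in E$ through (13), one power of $\zeta$ at a time. At the power $\zeta^j$, the functional still to be expressed depends linearly on $R$ and has level at most $2M+j$. Therefore
$$\operatorname{codim}\mathcal K\le4NJ(2M+J+4N)\le8NJ^2=\frac{8\Lambda^2}{L}M^3\le\frac1{48}\dim E .$$

*Height.* We have $e^{z_i\zeta\mu}=\exp(\Omega z_i\hat\zeta\hat\mu)$. Also, since $S_0$ is conjugate to $\partial_\lambda$,
$$(\varpi^{-3}S_0)^\beta\hat\mu^i=\frac{\beta!}{\Omega^\beta}\sum_{l=0}^\beta\frac{(4\Omega/5)^l}{l!}\sum_{s=0}^l(-1)^s\binom ls\binom{\frac{i+5s}2-\frac14}{\beta}\,\hat\mu^{\,i+5l-2\beta}.$$
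All indices involved are $O(N)$. The last binomial coefficient has size $e^{O(N)}$ and denominator dividing $8^\beta$. By (7), each functional (13) is proportional to a small one. There are $O(N^3)$ of them, so (H1) gives $h(\mathcal K)=O(N^4)=O(N\dim E)$. ∎

### 5.3 Proof of the Main Theorem

Suppose that $y$ has two algebraic points $z_1\ne z_2$. By Lemmas 5, 6 and 7, Theorem 2 applies with $m=2$ for all large multiples $N$ of $30$. It gives a proper invariant subvariety $Y$ containing $\mathbf x$, and hence containing $\gamma$.

**Reduction to $z_1=0$.** Suppose that $z_1z_2\ne0$. The functions $y_i(\zeta)=z_i^2y(z_i\zeta)$ satisfy $y_i''=6y_i^2-z_i^5\zeta$. Since $\gamma\subset Y$, Lemma 2 gives $z_1^5=z_2^5$ and $y_1=y_2$. Thus $\omega^2y(\omega z)=y(z)$ for a primitive fifth root of unity $\omega$.

The Laurent series of $y$ at the origin then contains only the powers $z^{5j-2}$. Either $y(0)=y'(0)=0$, or the origin is a pole with $b=0$. In both cases the origin is an algebraic point. So we may assume that $z_1=0$ and $z_2\neq0$. Put $x_0=x(0)$.

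**The point $x_0$ has small height.** Now $\mathcal X\cong X_0\times X$, and $D$ acts only on the second factor. By (F2), $X$ has no proper nonempty invariant subvariety. So $Y=Y_0\times X$, where $Y_0\subset X_0$ is a curve or the point $x_0$.

If $Y_0$ were a curve, Lemma 4(i) would give $\deg Y\ge e_0\cdot N^3\cdot N^2\cdot N^2\ge N^{10}$. Theorem 2 gives $\deg Y=O(N^9)$, a contradiction.

Hence $Y_0=\{x_0\}$. Then $\deg Y\ge e_0\cdot N^2\cdot N^2\ge N^7$, while Theorem 2 gives $h(Y)=O(N^{10})$. Every algebraic point of the closure of $Y$ has height at least $k\,h(W_k(x_0))$. By (H3), $h(W_k(x_0))=O(N^2)$.

Apply this with $N$ replaced by a fixed multiple $N^*\ge 2N+M+J$ of $N$. By (7), the ratio of the two scaling factors has height $O(1)$. Using (H1), we obtain in the scaling attached to $N$
$$h\big(W_{N^*}(x_0)\big)=O(N^2)\quad\text{in the window }(N^*,N^*).\tag{15}$$

**The contradiction.** We run the argument again with $m=1$ and the single point $z_2$, taking $\Lambda$ large enough for both uses of Lemma 6. Let $\mathcal K\subset E$ consist of all functionals of order $J$. Its codimension is at most $2NJ\le\frac1{48}\dim E$.

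The jets modulo $\zeta^J$ of sections of $W_{2N}$ along $\gamma$ form the space
$$\big(e^{-z_2\zeta\mu}\,W_{N^*}(x_0)[\zeta]\big)\cap\mathbb V_{2N}[\zeta]\pmod{\zeta^J}.\tag{16}$$
One inclusion is (14). For the other, the lowest coefficient of an element of (16) lies in $W_{2N}(x_0)$. Subtract the appropriate power of $\zeta$ times a section with this value, and continue.

The coordinates of (16) with index at most $M$ depend only on the window $(N^*,N^*)$. By (15), the direct sum of $J$ copies of $W_{N^*}(x_0)$ has height $O(N^3)$, and its dimension is $O(N^2)$. Truncated multiplication by $e^{-z_2\zeta\mu}$ is a unipotent matrix with small entries, so it adds $O(N^3)$ to the height. We obtain $\mathcal K$ from the result by coordinate intersections, a coordinate projection and passage to the annihilator. Thus $\mathcal K$ is defined over $K$, and (H1) gives $h(\mathcal K)=O(N^3)=O(N\dim E)$.

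Lemmas 5 and 6 and Theorem 2 now give a proper nonempty invariant subvariety of $\mathcal X\cong X$. This contradicts (F2), and the Main Theorem is proved. ∎

## 6 Concluding Remarks

The theorem concerns the pairs $(y(z),y'(z))$ and $(a,b)$. It does not show that a particular member of a pair, such as the position of a pole, is transcendental. It also leaves open whether the tritronquée has an algebraic point at all.

Three properties of P-I drive the proof: the Plücker coordinates have only simple poles, the bilinear identity is the same for all solutions, and the linear problem at a pole has an explicit product formula. It is natural to look for the same structure in the other Painlevé equations. We have not done so here.

## Appendix A

We prove a $p$-adic bound for the coefficients $\varphi_n(a,b)$ of Lemma 3(iv). By (4), they satisfy
$$2n\varphi_n+28b\varphi_{n-1}+\tfrac{a^2}4\varphi_{n-3}-\tfrac a2(n-2)\varphi_{n-4}+\tfrac{(2n-7)(2n-3)}{16}\varphi_{n-5}=0.\tag{17}$$

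Let $p>7$ and $\vartheta=p^{-1/(5(p-1))}$. Then
$$\vartheta^{5j}\le|j!|_p\le p(j+1)\vartheta^{5j}.$$
Give $\mathbb C_p[a,\mu^{\pm1}]$ the Gauss norm with $\|a\|=\vartheta^4$ and $\|\mu\|=\vartheta$.

**Lemma 8.** *The operator $\varphi_n(a,-\mathcal L_a/28)$ has norm at most $p(n+1)\vartheta^n$.*

*Proof.* Let $e_1,e_2,e_3$ be the elementary symmetric functions of $\lambda_1,\lambda_2,\lambda_3$. Put
$$\alpha=\sqrt{e_1},\qquad F=\tfrac45\alpha^5-\alpha(2e_2+a),\qquad \mathsf K=\alpha^{-1}e^{-F}.$$
Then $\partial_iF=2\alpha\lambda_i+\beta$, where $\beta=-(2e_2+a)/2\alpha$. It follows that
$$(\partial_iF)^2-4\lambda_i^3+2a\lambda_i=\beta^2-4e_3,$$
and that $\partial_i^2F-\partial_iF/e_1$ does not depend on $i$. Hence, with $\mathsf L_i=\partial_i^2-4\lambda_i^3+2a\lambda_i$,
$$\mathsf L_1\mathsf K=\mathsf L_2\mathsf K=\mathsf L_3\mathsf K.\tag{18}$$

Put $\lambda_1=\nu^2$, $\lambda_2=\lambda$ and $\lambda_3=\lambda+t$. Expanding at $\nu=\infty$ gives
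$$F=\tfrac45\nu^5-a\nu+\tfrac12\nu t^2+G,\qquad G\in\nu^{-1}\,\mathbb Z[\tfrac1{10}][a,\lambda,t][[\nu^{-1}]].$$
The series $G$ is homogeneous of weight $5$ when $\nu,\lambda,t,a$ have the weights $1,2,2,4$.

Let $\mathbb E$ be the formal Gaussian mean, with $\mathbb E\,t^{2j}=(2j-1)!!\,\nu^{-j}$ and vanishing odd moments. Define differential operators $Q_n$ in $\lambda$ by
$$\sum_{n\ge0}Q_n\nu^{-n}=\mathbb E\Big[\Big(1+\frac{2\lambda+t}{\nu^2}\Big)^{-1/2}e^{-G}\sum_{j\ge0}t^j\frac{\partial_\lambda^j}{j!}\Big].\tag{19}$$
Each $Q_n$ is a finite sum, and $Q_0=1$. Up to a constant, the formal integral $\int\mathsf K\,\psi(\lambda_3)\,d\lambda_3$ equals
$$\nu^{-3/2}e^{a\nu-\frac45\nu^5}\sum_n\nu^{-n}(Q_n\psi)(\lambda).$$
Formal Gaussian integration commutes with $\partial_\nu$ and allows integration by parts. So, by (18), applying $\mathsf L_1$ to this series is the same as replacing $\psi$ by $\mathsf L\psi$, where $\mathsf L=\partial_\lambda^2-4\lambda^3+2a\lambda$. Thus the $Q_n$ satisfy (17), with $-28b$ replaced by right multiplication by $\mathsf L$. We obtain the product formula
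$$Q_n=\varphi_n(a,-\mathsf L/28).$$

Substitute $S_a$ for $\partial_\lambda$, and give $\nu,t$ the norms $\vartheta,\vartheta^2$. The series $e^{-G}$ and $e^{\pm(a\mu-\frac45\mu^5)}$ have Gauss norm at most $1$, since $|j!|_p\ge\vartheta^{5j}$. The operator $\mu^{1/2}(\partial_\lambda^j/j!)\mu^{-1/2}$ sends $\mu^i$ to $\binom{i/2-1/4}{j}\mu^{i-2j}$. Hence $\|S_a^j/j!\|\le\vartheta^{-2j}$, and the bracket in (19) has norm at most $1$.

Finally, $|(2j-1)!!|_p\le|j!|_p$. So $\mathbb E$ increases the norm of $t^{2j}$ by a factor at most $p(j+1)$. Only $j\le n$ contributes to $Q_n$, and the bound follows. ∎

## Appendix B

We complete the proof of Theorem 1. By (H4) and (9), it suffices to show that
$$h(I_\kappa)=O(\kappa nN)\dim\Gamma_\kappa,\tag{20}$$
uniformly in $\kappa$. We expand along the polar divisors. In the $i$-th factor we use the coordinates (2), with $a_i=z_i\zeta$ and $b_i=u_i/7$.

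**Local norms.** At each place we choose a radius $\vartheta_{\mathfrak p}$ and a submultiplicative norm on the polynomials in $\zeta,b_1,\dots,b_m$.

- At an infinite place, take $\vartheta_{\mathfrak p}=N^{1/5}$ and the weighted $\ell^1$ norm with $\|\zeta\|=\vartheta_{\mathfrak p}^4$ and $\|b_i\|=\vartheta_{\mathfrak p}^6$.
- Above a prime $p\le N$ that is not bad, take $\vartheta_{\mathfrak p}$ as in Appendix A. Use the operator norm on $\mathbb C_p[\zeta,\mu_1^{\pm1},\dots,\mu_m^{\pm1}]$, where $\|\zeta\|=\vartheta_{\mathfrak p}^4$, $\|\mu_i\|=\vartheta_{\mathfrak p}$, and $b_i$ acts as $-\mathcal L_{a_i}/28$ in the variable $\mu_i$.
- At the other places, take $\vartheta_{\mathfrak p}=1$ and the Gauss norm.

In every case
$$\big|\log\vartheta_{\mathfrak p}-\log|\varpi|_{\mathfrak p}\big|=O(c_{\mathfrak p}).\tag{21}$$
By the product formula, $\sum d_{\mathfrak p}\log\vartheta_{\mathfrak p}=O(1)$.

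These norms have two further properties. The first is
$$\|\varphi_j(a_i,b_i)\|\le\vartheta_{\mathfrak p}^j\,e^{O(c_{\mathfrak p}N)}\qquad(j=O(N)).\tag{22}$$
At infinity, (17) gives $\|\varphi_j\|\le\vartheta_{\mathfrak p}^j(CN)^j/j!$. For the operator norms, (22) is Lemma 8. For the Gauss norms, it holds because $2^{O(j)}j!\,\varphi_j$ has integer coefficients.

The second concerns leading terms. Order monomials lexicographically by their degrees in $b_1,\dots,b_m,\zeta$. If $\alpha\,\zeta^e\prod b_i^{l_i}$ is the highest term of a polynomial $P$, then
$$|\alpha|_{\mathfrak p}\le\|P\|\,\vartheta_{\mathfrak p}^{-4e-6\sum l_i}.\tag{23}$$
This needs proof only for the operator norms. By (4), the highest term of $P\cdot1$ is $\alpha\,\zeta^e\prod14^{-l_i}l_i!\,\mu_i^{l_i}$. Now use $|l_i!|_p\ge\vartheta_{\mathfrak p}^{5l_i}$.

Extend the norms to power series in $v_1,\dots,v_m$ by
$$\|v_i\|=\exp(-C_1c_{\mathfrak p}N^2),$$
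with $C_1$ a large constant.

**The coordinates.** On $\Theta$, the bundle $W_k$ has the basis formed by the $\lambda^l\varphi$ and $\lambda^lS\varphi$. It is obtained from $\tilde w_1,\dots,\tilde w_k$ by a triangular matrix over $\mathbb Q[a,b]$ with constant diagonal. Apply the same matrix off $\Theta$. This gives a frame $f^{(d)}$, indexed by the degrees $d=-1,1,\dots,k-1$ on $\Theta$. We claim that
$$\|f^{(d)}_j\|\le\vartheta_{\mathfrak p}^{\,j+d}\,e^{O(c_{\mathfrak p}N)}\qquad(-k<j\le2M).$$

For the term constant in $v$, this follows from (22) and the formula for $S$. For the remaining terms, note that $f_j^{(d)}$ is $(vH)^{-1}$ times a polynomial, and that $vH=-1+O(v)$. By (F3), this polynomial has degree $O(N)$. Its coefficients in $v$ have norm $e^{O(N\log N)}$, and norm at most $1$ when $c_{\mathfrak p}=0$. When $c_{\mathfrak p}\ne0$ we have $c_{\mathfrak p}N^2\ge N\log N$. So, for large $C_1$, the terms divisible by $v$ also satisfy the claim.

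By (21), the rescaled entries $\varpi^{-j-d}f_j^{(d)}$ have norm at most $e^{O(c_{\mathfrak p}N)}$. Compute the coordinates of $\iota_k$ in the tensor product of the frames $\varpi^{-d}f^{(d)}$. They are minors of size $O(n)$, multiplied by $\hat\zeta^e$ with $e=O(nN)$. So every monomial $F$ of degree $\kappa$ in these coordinates satisfies
$$\|F\|\le e^{O(c_{\mathfrak p}\kappa nN)}.\tag{24}$$

**Leading terms.** Define the leading term of a nonzero element of $\Gamma_\kappa$ as follows. First take the lowest power of $v_1$, then the lowest power of $v_2$ if $m=2$, and then the highest term in the sense of (23).

In our frame, an element of $\Gamma_\kappa$ is a polynomial of degree $O(\kappa nN)$ in $\zeta,y_i,y_i'$, divided by $\prod H_i^{\kappa k^{m-1}}$. By Lemma 1(ii), a nonzero polynomial cannot vanish along $\Theta$. So in the leading term the exponents of the $v_i$ are at most $\kappa k^{m-1}=O(\kappa n/N)$. The other exponents are $O(\kappa nN)$.

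Exactly $\rho=\dim\Gamma_\kappa$ monomials occur as leading monomials. The coefficients at these monomials are linear coordinates on $\Gamma_\kappa$. Thus $I_\kappa$ is the kernel of a matrix with $\rho$ independent rows, whose columns are the monomials $F$. Its height is the height of the vector of $\rho\times\rho$ minors.

Let $\Sigma=O(\rho\kappa nN)$ be the sum of the weights $4e+6\sum l_i$ of the leading monomials. We claim that each minor has absolute value at most
$$\vartheta_{\mathfrak p}^{-\Sigma}\,e^{O(c_{\mathfrak p}\rho\kappa nN)}.$$
At an infinite place, the norm bounds every coefficient, so this follows from (24). At a finite place, make the minor triangular by column operations with multipliers of absolute value at most $1$. The new columns still satisfy (24). Each diagonal entry is zero or the leading coefficient of its column, so (23) applies. In both cases the powers of the $v_i$ cost a factor $\exp O(c_{\mathfrak p}N^2\cdot\kappa n/N)$ per row, which is within the claimed bound.

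Sum over all places, using $\sum d_{\mathfrak p}\log\vartheta_{\mathfrak p}=O(1)$ and $\sum d_{\mathfrak p}c_{\mathfrak p}=O(1)$. The number of minors is $e^{O(\rho\kappa n)}$. This gives (20). ∎
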